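\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}{Definition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\newcommand{\G}{\Gamma}
\newcommand{\La}{\Lambda}
\newcommand{\Si}{\Sigma}
\newcommand{\s}{\sigma}
\newcommand{\eps}{\epsilon}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\Prob}{\operatorname{Prob}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Rok}{\operatorname{Rok}}
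\newcommand{\Past}{\operatorname{Past}}

\begin{document}
\title{A Kolmogorov--Sinai theorem for free groups\\ and a canonical value of sofic entropy}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The entropy of a stationary process is the conditional entropy of the present given the past. For actions of free groups, three other notions have taken the place of this formula: the $f$-invariant, which can be negative; Rokhlin entropy, which is hard to compute; and sofic entropy, which involves a choice of approximation. This paper shows that the classical formula survives if the past is defined by a Gaussian branching random walk on the Cayley tree. For every finite-valued process, the resulting number is a measure-conjugacy invariant. It equals the growth rate of Rokhlin entropy over finite-index subgroups. It equals the $f$-invariant relative to the remote past, which does not depend on the generator. It also equals sofic entropy with respect to one approximation that works for all processes at once. As an application, we determine the typical number of solutions in every planted block model over a free group. The proof is inspired by spatial coupling in coding theory.
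\end{abstract}

\noindent
{\bf Keywords}: sofic entropy, Rokhlin entropy, $f$-invariant, planted models\\
{\bf MSC}: 37A35

\tableofcontents

\section{Introduction}

The entropy of a finite-valued stationary process $(x_n)_{n\in\Z}$ is $H(x_0\mid x_{-1},x_{-2},\ldots)$. By the Kolmogorov--Sinai Theorem, it is a measure-conjugacy invariant. For an aperiodic ergodic process, it is the infimum of the Shannon entropies of generating partitions, and it is the growth rate of the number of typical words. By the Rokhlin--Sinai Theorem, the remote past is the largest factor of entropy zero. See \cite{rokhlin} for these facts.

For non-amenable groups these descriptions have led to separate theories. Counting typical words led to Bowen's $f$-invariant \cite{bowen-f} and to sofic entropy \cite{bowen-sofic}. Minimizing over generators led to Rokhlin entropy \cite{seward-krieger}. How these are related is a basic problem of the subject \cite{bowen-icm}. It is complicated by the role of the sofic approximation. Sofic entropy can be $-\infty$, and it need not be additive under direct products \cite{austin}. Airey, Bowen and Lin \cite{abl} found a subshift with two different positive topological sofic entropies, and asked about the measure-preserving case. Conditioning on a past has so far served in general only as an upper bound (see \S\ref{sec:coding}). This paper shows that, for free groups, a suitable past ties all of these notions together.

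To state the results, let $\G$ be the free group with basis $s_1,\ldots,s_r$ and identity $e$. Let $S=\{s_1^{\pm1},\ldots,s_r^{\pm1}\}$. The Cayley tree has edges $\{g,gs\}$ for $g\in\G$, $s\in S$, and $B_R$ is its ball of radius $R$ about $e$. For a finite set $A$, let $\Prob_\G(A^\G)$ be the space of probability measures invariant under the shift $(gx)_f=x_{g^{-1}f}$, with the weak* topology. For $D\subset\G$, write $x_D$ for the restriction of $x$ to $D$, and also for the $\s$-algebra it generates. All $\s$-algebras are taken modulo null sets.

\begin{defn}
Let $\phi:\G\to\R$ be the random function with $\phi(e)=0$ whose increments $\phi(gs_i)-\phi(g)$ are independent standard Gaussians. The {\bf past} is $\Past(\phi)=\{g:\phi(g)<0\}$. The {\bf Kolmogorov--Sinai entropy} of $\mu\in\Prob_\G(A^\G)$ is
$$h(\mu):=\E_\phi\big[H_\mu(x_e\mid x_{\Past(\phi)})\big].$$
\end{defn}

For a subgroup $\La\le\G$, let $\Rok(\La,\mu)$ be the infimum of $H_\mu(\gamma)$ over countable partitions $\gamma$ of $A^\G$ whose $\La$-translates generate the Borel $\s$-algebra. When $\La$ acts ergodically this is the usual {\bf Rokhlin entropy}.

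Given a homomorphism $\s:\G\to\Sym(n)$, write $v\cdot g=\s(g^{-1})v$ for $v\in[n]=\{1,\ldots,n\}$. The {\bf empirical measure} of a labeling $x:[n]\to A$ is the law of $(x(v\cdot g))_{g\in\G}$ for uniformly random $v$. For $\cO\subset\Prob_\G(A^\G)$, let $\Omega(\cO,\s)$ be the set of labelings whose empirical measure lies in $\cO$. A sequence $\Si=\{\s_k:\G\to\Sym(n_k)\}$ is a {\bf sofic approximation} if, for each $g\ne e$, the proportion of points fixed by $\s_k(g)$ tends to $0$. The {\bf sofic entropy} of $\mu$ is
$$h_\Si(\mu)=\inf_{\cO\ni\mu}\ \limsup_{k\to\infty}\ n_k^{-1}\log|\Omega(\cO,\s_k)|,$$
where $\cO$ ranges over open sets. The main theorem is the following.

\begin{thm}\label{thm:main}
There is a sofic approximation $\Si^*$ to $\G$ such that, for every finite $A$ and every $\mu\in\Prob_\G(A^\G)$,
$$h(\mu)\ =\ \inf_{[\G:\La]<\infty}\frac{\Rok(\La,\mu)}{[\G:\La]}\ =\ h_{\Si^*}(\mu).$$
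In particular, $h$ is a measure-conjugacy invariant and does not depend on the basis of $\G$.
\end{thm}

\begin{cor}\label{cor:main}
\begin{enumerate}
\item The sofic entropy $h_{\Si^*}$ is never $-\infty$, and it is additive under direct products.
\item Restricting an action to a subgroup of index $N$ multiplies $h$ by $N$.
\item If $\mu$ factors onto every finite transitive action of $\G$, then
$$\Rok(\G,\mu)=h(\mu)=\max_\Si h_\Si(\mu).$$
\end{enumerate}
\end{cor}

\begin{remark}
No ergodicity, mixing or Gibbs property is assumed. By \cite{seward-krieger}, every non-atomic ergodic action of finite Rokhlin entropy is conjugate to a shift on a finite alphabet, so it is covered. This includes the action of $\G$ on its profinite completion. The product of that action with any $\mu$ satisfies the hypothesis of item 3.
\end{remark}

\subsection{The remote past}

The {\bf remote past} determined by $\phi$ is the $\s$-algebra
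$$\cT_\phi=\bigcap_{t\in\R}x_{\{\phi<t\}}.$$
By Lemma \ref{lem:tail}, it is almost surely equal to a non-random $\G$-invariant $\s$-algebra $\Pi$. We call $\Pi$ the {\bf Pinsker factor} of $\mu$.

Suppose $\cG$ is an invariant $\s$-algebra in some extension of $(A^\G,\mu)$. Put
$$h(x\mid\cG)=\E_\phi\big[H(x_e\mid x_{\Past(\phi)}\vee\cG)\big],$$
and let $f(x\mid\cG)$ be the relative $f$-invariant, whose definition is recalled in \S\ref{sec:f}. The next result is the analogue of the Rokhlin--Sinai Theorem.

\begin{thm}\label{thm:pinsker}
Let $\mu\in\Prob_\G(A^\G)$.
\begin{enumerate}
\item $h(\mu)=f(x\mid\Pi)=\max_\cG f(x\mid\cG)$, where $\cG$ ranges over invariant $\s$-algebras in extensions of $\mu$.
\item $\Pi$ is the largest invariant $\s$-algebra $\cG$ of $(A^\G,\mu)$ with $h(x\mid\cG)=h(\mu)$.
\item $\Pi$ is preserved by measure-conjugacies.
\end{enumerate}
\end{thm}

So $h(\mu)=0$ if and only if the process is determined by its remote past. If the remote past is trivial, then $h(\mu)$ is the $f$-invariant. Other Pinsker factors for sofic groups, defined through microstates, are studied in \cite{hayes}.

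\subsection{Random sofic approximations}

The approximation $\Si^*$ is drawn from planted models like the one in \cite{abl}. A {\bf type} on a finite set $B$ is a tuple $W=(W_1,\ldots,W_r)$ of probability vectors on $B\times B$ whose $2r$ marginals are all equal to one vector $W_0$. The type of an invariant measure on $B^\G$ consists of the laws of $(z_e,z_{s_i})$. The type of a pair $(\s,z)$, with $z:[n]\to B$, is the type of its empirical measure. Each type $W$ belongs to a unique {\bf Markov chain}: draw $z_e$ from $W_0$, and label the tree outward using the transition probabilities of the $W_i$.

\begin{defn}
Let $\nu$ be a Markov chain of type $W$. Fix types $W^{(n)}\to W$ such that $nW^{(n)}$ is integer-valued (they exist by Lemma \ref{lem:round}). The {\bf planted model} $\PP^\nu_n$ is the uniform measure on pairs $(\s,z)\in\Hom(\G,\Sym(n))\times B^n$ of type $W^{(n)}$. Let $Z(\s)$ be the number of $z$ for which $(\s,z)$ has this type. When $|B|=1$ we get the {\bf uniform model} $\PP^u_n$.
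\end{defn}

\begin{thm}\label{thm:random}
Let $\nu$ be a Markov chain and let $\mu\in\Prob_\G(A^\G)$.
\begin{enumerate}
\item For every $\eps>0$ there is an open $\cO\ni\mu$ such that
$$\lim_{n\to\infty}n^{-1}\log\PP^\nu_n\big(|\Omega(\cO,\s)|\ge \exp(n(h(\mu)+\eps))\big)=-\infty.$$
\item Suppose the Pinsker factor of $\mu$ is a factor of $\nu$. If $\s_n$ is drawn from $\PP_n^\nu$, then almost surely $\Si=\{\s_n\}$ is a sofic approximation and $h_\Si(\mu)=h(\mu)$.
\item Under $\PP^\nu_n$, the quantity $n^{-1}\log Z(\s)$ converges in probability to $h(\nu)$.
\end{enumerate}
\end{thm}

\begin{remark}
In \cite{abl}, where the group is a free product of finite cyclic groups, the larger entropy is found inside an event of at least exponentially small probability. Item 1 says that, over a free group, no such event can raise the entropy of a measure above $h$. Item 2 says that all planted models which carry the Pinsker factor give the same value. We do not claim that every sofic approximation gives $h(\mu)$ or $-\infty$.
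\end{remark}

\begin{remark}
The planted model is a regular version of the sparse stochastic block model. Given $\s$, the hidden labeling is uniform on a set of size $Z(\s)$. So item 3 determines the limiting mutual information between graph and labeling, for any number of communities and all parameters. For the Erd\H{o}s--R\'enyi version, a formula under a convexity hypothesis is proved in \cite{ckpz}. See \cite{dm} for the difficulties that arise without it.
\end{remark}

\subsection{Random pasts from a coding theory viewpoint}\label{sec:coding}

Kieffer \cite{kieffer} computed entropy for amenable groups by ordering the group according to i.i.d.\ labels and conditioning on the resulting past. For general groups this gives an upper bound for Rokhlin entropy \cite{seward-weak}. The bound is attained for Gibbs measures with suitable uniqueness or mixing properties, by work of Alpeev \cite{alpeev} and of Austin and Podder \cite{ap}. Seward \cite{seward-weak} also relates the Rokhlin entropies of finite-index subgroups to products with profinite actions. Our upper bounds in \S\ref{sec:periodic} follow these ideas. The new ingredient is a matching lower bound for all processes.

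The choice of past comes from coding theory, and the following description is only motivation. Suppose the symbols of a sparse parity-check code are revealed in i.i.d.\ order. Local inference gives little until a critical time, when an avalanche determines many symbols at once. Because of the avalanche, the conditional entropies add up to more than the entropy of the code. Kudekar, Richardson and Urbanke \cite{kru} showed that this gap closes if the code is spread along a line and decoded from one end. This is called {\bf spatial coupling}. A proof by shifting the decoding front is given in \cite{yjnp}, and \cite{gmu} uses coupling to study uncoupled models.

The function $\phi$ spreads the tree along a line. Its useful feature is that an entire branch can be moved in time by changing a single Gaussian. This prevents different branches from cooperating in an avalanche.

The arguments for planted models also have precedents. Shriver \cite{shriver1} expressed the expected number of microstates in a block model as a maximum of relative $f$-invariants. Second moment criteria in terms of joinings appear in \cite{bbs,shriver2}. Theorem \ref{thm:pinsker} is what allows us to verify such a criterion in general.

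\subsection{The strategy and a key lemma}

The proofs rest on one inequality.

\begin{lem}[Key Lemma]\label{lem:key}
For every $\mu\in\Prob_\G(A^\G)$, we have $f(x\mid\Pi)\ge h(\mu)$.
\end{lem}

Section \ref{sec:f} collects facts about the $f$-invariant. In \S\ref{sec:periodic} we approximate $\phi$ by periodic functions. This bounds both relative $f$-invariants and Rokhlin entropies in terms of $h$. In \S\ref{sec:reduction}, these bounds and the Key Lemma give Theorem \ref{thm:pinsker} and the first equality of Theorem \ref{thm:main}. The Key Lemma is proved in \S\ref{sec:key}. Sections \ref{sec:first} and \ref{sec:higher} prove Theorem \ref{thm:random} by moment computations, and \S\ref{sec:universal} constructs $\Si^*$.

\section{The $f$-invariant}\label{sec:f}

A {\bf process} on a probability-measure-preserving action of $\G$ is a family $y=(y_g)_{g\in\G}$ of countably-valued random variables with $y_g(\omega)=y_e(g^{-1}\omega)$ and $H(y_e)<\infty$. Let $y^R$ be the process $y^R_g=(y_{gb})_{b\in B_R}$. For an invariant $\s$-algebra $\cG$, define
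\begin{align*}
F(y\mid\cG)&=\sum_{i=1}^rH(y_e,y_{s_i}\mid\cG)-(2r-1)H(y_e\mid\cG)
=H(y_e\mid\cG)-\sum_{i=1}^rI(y_e;y_{s_i}\mid\cG),\\
f(y\mid\cG)&=\inf_RF(y^R\mid\cG).
\end{align*}
Here $I$ is mutual information. Thus $f(y\mid\cG)\le F(y\mid\cG)\le H(y_e\mid\cG)$. We omit $\cG$ when it is trivial. In that case $F(y)$ depends only on the type $W$ of $y$, and we also write it as $F(W)$.

The next lemma is due to Bowen \cite{bowen-f,bowen-markov}. We include the proof in the relative form that we need.

\begin{lem}\label{lem:f}
Let $y,w$ be processes and let $\cG$ be invariant.
\begin{enumerate}
\item $F(y^R,w^{R'}\mid\cG)$ is non-increasing in $R$ and in $R'$.
\item $f(y,w\mid\cG)=f(w\mid\cG)+f(y\mid w_\G\vee\cG)$.
\item If $y_\G\vee\cG=w_\G\vee\cG$, then $f(y\mid\cG)=f(w\mid\cG)$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $u,\xi$ be processes such that $\xi_e$ is a function of $u_e$. Fix $s\in S$ and replace $u_g$ by $(u_g,\xi_{gs})$. Then $H(u_e\mid\cG)$ increases by $c=H(\xi_s\mid u_e\vee\cG)$, and each of the $r$ edge terms in $F$ increases by at most $2c$. One edge term equals $H(u_e,u_s\mid\cG)$. It increases by at most $c$, because $\xi_s$ is a function of $u_s$. So $F$ does not increase. Raising $R$ or $R'$ by one amounts to finitely many such replacements, which proves item 1.

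By martingale convergence,
$$F(y^R,w^{R'}\mid\cG)-F(w^{R'}\mid\cG)\longrightarrow F(y^R\mid w_\G\vee\cG)\qquad(R'\to\infty).$$
Now let $R\to\infty$. By item 1, the iterated limit of $F(y^R,w^{R'}\mid\cG)$ is $f(y,w\mid\cG)$. This proves item 2. Under the hypothesis of item 3, item 2 shows that both sides equal $f(y,w\mid\cG)$.
\end{proof}

The following results are used only from \S\ref{sec:first} onward.

\begin{thm}[Bowen \cite{bowen-markov,bowen-annealed}]\label{thm:bowen}
Let $y$ be a finite-valued process with law $\lambda$. If $\lambda$ is a Markov chain, then $f(y)=F(y)$. For every $\lambda$,
$$f(y)=\inf_{\cO\ni\lambda}\ \limsup_{n\to\infty}\ n^{-1}\log\E^u_n|\Omega(\cO,\s)|.$$
\end{thm}

\section{Periodic approximations to the past}\label{sec:periodic}

We begin with two observations. First, martingale convergence gives
\begin{equation}\label{eq:local}
h(x\mid\cG)=\inf_R\ \E_\phi\big[H(x_e\mid x_{\Past(\phi)\cap B_R}\vee\cG)\big].
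\end{equation}
In particular, $h$ is upper semi-continuous on $\Prob_\G(A^\G)$. Second, the law of $\phi$ modulo additive constants is invariant under left translation.

\begin{lem}\label{lem:tail}
There is an invariant $\s$-algebra $\Pi$ with $\cT_\phi=\Pi$ for almost every $\phi$.
\end{lem}

\begin{proof}
Fix $\xi\in L^2(\mu)$. The map $\phi\mapsto\E_\mu[\xi\mid\cT_\phi]\in L^2(\mu)$ is measurable, since it is an iterated limit of the maps $\phi\mapsto\E_\mu[\xi\mid x_{\{\phi<t\}\cap B_R}]$. Changing finitely many increments changes $\phi$ by a bounded function, and so does not change $\cT_\phi$. By Kolmogorov's zero-one law, the map is almost surely constant. Applying this to a countable dense set of $\xi$ shows that $\cT_\phi$ is almost surely constant. Its value is invariant because the law of $\phi$ modulo constants is invariant.
\end{proof}

Call $\ell:\G\to\Z$ {\bf periodic} if it is invariant under left translation by a finite-index subgroup $\La$. Let $T$ be a set of representatives of the cosets $\La g$, and define
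$$H_\ell(x\mid\cG)=\frac1{|T|}\sum_{g\in T}H\big(x_g\mid x_{\{\ell<\ell(g)\}}\vee\cG\big).$$
Equivalently, this is the mean of $H(x_e\mid x_{\{v<v(e)\}}\vee\cG)$ over all $v$ in the finite shift-orbit of $\ell$. So it does not depend on the choice of $\La$ or $T$.

\begin{lem}\label{lem:periodic}
For every invariant $\cG$ and every $\eps>0$, there is a periodic $\ell$ with $H_\ell(x\mid\cG)\le h(x\mid\cG)+\eps$.
\end{lem}

\begin{proof}
Choose $R$ that attains the infimum in (\ref{eq:local}) to within $\eps/2$. Let $Q$ be a finite quotient of $\G$ into which $B_R$ injects. Let $M,L$ be positive integers. For $q\in Q$ and $1\le i\le r$, let $c(q,i)$ be the integer part of $M$ times a standard Gaussian, chosen independently. Define a right action of $\G$ on $Q\times\Z/L\Z$ by
$$(q,k)\cdot s_i=(qs_i,\ k+c(q,i)).$$
Let $\ell_{q,k}(g)\in\{0,\ldots,L-1\}$ be the second coordinate of $(q,k)\cdot g$. These functions are periodic, and the shift permutes them as $\G$ permutes the pairs $(q,k)$.

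Choose $(q,k)$ uniformly. Distinct edges of $B_R$ use distinct variables $c(\cdot,\cdot)$. As $L\to\infty$, the probability that any reduction modulo $L$ occurs within $B_R$ tends to $0$. So if $L\to\infty$ and then $M\to\infty$, the restriction of $(\ell_{q,k}-\ell_{q,k}(e))/M$ to $B_R$ converges in law to that of $\phi$. Almost surely $\phi(g)\ne0$ for $g\ne e$. Hence the set $\{\ell_{q,k}<\ell_{q,k}(e)\}\cap B_R$ converges in law to $\Past(\phi)\cap B_R$. For suitable $M,L$, it follows that
$$\E\big[H(x_e\mid x_{\{\ell_{q,k}<\ell_{q,k}(e)\}}\vee\cG)\big]\le h(x\mid\cG)+\eps.$$
The left side is an average of numbers of the form $H_\ell(x\mid\cG)$.
\end{proof}

\begin{prop}\label{prop:fupper}
If $\cG$ is an invariant $\s$-algebra in an extension of $\mu$, then
$$f(x\mid\cG)\le h(x\mid\cG)\le h(\mu).$$
\end{prop}

\begin{proof}
Let $\ell$ be periodic, with values in $\{0,\ldots,L-1\}$. Extend the system by an independent uniformly random element $v$ of the shift-orbit of $\ell$. Let $\cG'$ be generated by $\cG$ and $v$. Define processes $x^{(j)}$ by setting $x^{(j)}_g=x_g$ if $v(g)=j$ and $x^{(j)}_g=*$ otherwise. By independence and Lemma \ref{lem:f},
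$$f(x\mid\cG)=f(x^{(0)},\ldots,x^{(L-1)}\mid\cG')\le\sum_{j=0}^{L-1}H\Big(x^{(j)}_e\ \Big|\ \cG'\vee\bigvee_{i<j}x^{(i)}_\G\Big)=H_\ell(x\mid\cG).$$
Now apply Lemma \ref{lem:periodic}. The second inequality holds because conditioning reduces entropy.
\end{proof}

\begin{prop}\label{prop:coding}
For every $\eps>0$ there is a finite-index subgroup $\La$ with
$$\Rok(\La,\mu)\le[\G:\La]\,(h(\mu)+\eps).$$
\end{prop}

\begin{proof}
Choose a periodic $\ell:\G\to\{0,\ldots,L-1\}$ with $H_\ell(x)\le h(\mu)+\eps/2$. Let $\La$ and $T$ be as above. Put $T_j=\{g\in T:\ell(g)=j\}$ and $\cA_j=x_{\{\ell<j\}}$. Each $\cA_j$ is $\La$-invariant.

List the words in $A^{T_j}$ in order of decreasing conditional probability given $\cA_j$, breaking ties by a fixed rule. Let $N_j$ be the position of $x_{T_j}$ in this list. A word in position $m$ has conditional probability at most $1/m$, so
$$\E\log N_j\le H(x_{T_j}\mid\cA_j)\le\sum_{g\in T_j}H(x_g\mid\cA_j).$$
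Comparing the law of $N_j$ with the probability vector proportional to $1/m$ on $\{1,\ldots,|A|^{|T|}\}$ gives
$$H(N_j)\le\E\log N_j+\log(1+|T|\log|A|).$$

The variable $N_j$ and the $\s$-algebra $\cA_j$ determine $x_{T_j}$. Hence $\cA_j$ and the $\La$-translates of $N_j$ generate $\cA_{j+1}$. By induction, the $\La$-translates of $(N_0,\ldots,N_{L-1})$ generate everything. Therefore
$$\Rok(\La,\mu)\le|T|\,H_\ell(x)+L\log(1+|T|\log|A|).$$
We may shrink $\La$ without changing $\ell$ or $L$. Once $|T|=[\G:\La]$ is large, the last term is at most $|T|\eps/2$.
\end{proof}

\section{Reduction to the key lemma}\label{sec:reduction}

In this section we assume Lemma \ref{lem:key}.

\begin{proof}[Proof of the first equality in Theorem \ref{thm:main}]
Proposition \ref{prop:coding} gives one inequality. For the other, let $\La$ have finite index, and let $\gamma$ be a finite-entropy partition whose $\La$-translates generate. Consider the product of $(A^\G,\mu)$ with the uniform measure on $\G/\La$. Let $\cG$ be generated by $\Pi$ and the coordinate $c\in\G/\La$. Define a process $y$ by
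$$y_e(x,c)=\begin{cases}\gamma(x)&\text{if }c=\La,\\ *&\text{otherwise.}\end{cases}$$
If $c=g\La$, then the values $y_{g\lambda}=\gamma(\lambda^{-1}g^{-1}x)$ for $\lambda\in\La$ determine $x$. So $y_\G\vee\cG=x_\G\vee\cG$. By Lemmas \ref{lem:key} and \ref{lem:f},
$$h(\mu)\le f(x\mid\Pi)=f(x\mid\cG)=f(y\mid\cG)\le H(y_e\mid c)=\frac{H(\gamma)}{[\G:\La]}.\qedhere$$
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:pinsker}]
Item 1 is the combination of Lemma \ref{lem:key} and Proposition \ref{prop:fupper}.

For item 2, note that $h(x\mid\Pi)=h(\mu)$, since $\Pi\subset x_{\Past(\phi)}$ almost surely. Conversely, suppose $h(x\mid\cG)=h(\mu)$. By invariance, almost every $\phi$ satisfies
\begin{equation}\label{eq:ci}
H(x_g\mid x_{\{\phi<\phi(g)\}}\vee\cG)=H(x_g\mid x_{\{\phi<\phi(g)\}})\qquad\text{for all }g\in\G.
\end{equation}
Let $K=\{g_1,\ldots,g_m\}\subset\G$. Add a constant to $\phi$ so that it vanishes at a chosen vertex outside $K$. Given the values of $\phi$ outside $K$, its values on $K$ have a strictly positive density on $\R^m$. Fix typical values outside $K$, and put $E_t=\{g\notin K:\phi(g)<t\}$. Apply (\ref{eq:ci}) at $g_i$, with $\phi(g_1)<\cdots<\phi(g_m)$ and $\phi(g_i)=t$. By Fubini's Theorem, for almost every $t$ and every $i$,
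$$H(x_{g_i}\mid x_{E_t\cup\{g_1,\ldots,g_{i-1}\}}\vee\cG)=H(x_{g_i}\mid x_{E_t\cup\{g_1,\ldots,g_{i-1}\}}).$$
Sum over $i$. The $\s$-algebras $x_{E_t}$ decrease to $\Pi$ as $t\to-\infty$, so along such $t$,
$$H(x_K\mid\Pi\vee\cG)\ge H(x_K\mid x_{E_t}\vee\cG)=H(x_K\mid x_{E_t})\longrightarrow H(x_K\mid\Pi).$$
Since $K$ is arbitrary, $x$ and $\cG$ are conditionally independent given $\Pi$. But $\cG\subset x_\G$, so $\cG\subset\Pi$.

For item 3, let $x'$ be another finite-valued process that generates the same action. Let $\mu'$ be its law and $\Pi'$ its Pinsker factor. We have already shown that $h(\mu')=h(\mu)$. Therefore
$$h(\mu)\ge h(x\mid\Pi')\ge f(x\mid\Pi')=f(x'\mid\Pi')=h(\mu).$$
By item 2, $\Pi'\subset\Pi$. The reverse inclusion follows by symmetry.
\end{proof}

\section{The flow of information along the tree}\label{sec:key}

This section proves the Key Lemma. Think of $x_g$ as being revealed at time $\phi(g)$. We measure how much of the information about a given variable arrives from each part of the tree.

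Fix $\delta>0$. For any function $\phi:\G\to\R$, put $D_t=\{g:\phi(g)<t\}$. For a finite-valued function $\xi$ of $x$ and a set $P\subset\G$, define
\begin{align*}
J(\xi,P;\phi)&=\frac1\delta\int_\R I\big(\xi;\,x_{P\cap D_{t+\delta}}\mid x_{D_t}\big)\,dt\\
&=\frac1\delta\int_\R\Big[H(\xi\mid x_{D_t})-H\big(\xi\mid x_{D_t\cup(P\cap D_{t+\delta})}\big)\Big]\,dt.
\end{align*}
This quantity is non-negative. It does not decrease when $P$ is enlarged or $\xi$ is refined. It is unchanged when a constant is added to $\phi$.

The function $t\mapsto H(\xi\mid x_{D_t})$ is non-increasing, with limits $H(\xi\mid\cT_\phi)$ at $-\infty$ and $0$ at $+\infty$. Hence, for every $\phi$ and every $\delta$,
\begin{equation}\label{eq:total}
J(\xi,P;\phi)\le J(\xi,\G;\phi)=H(\xi\mid\cT_\phi)\le H(\xi).
\end{equation}
Let $j(\xi,P)=\E_\phi[J(\xi,P;\phi)]$. Then $j(\xi,\G)=H(\xi\mid\Pi)$.

For $s\in S$, the {\bf branch} $C_s$ is the set of reduced words that begin with $s$. Exactly one edge of the Cayley tree joins $C_s$ to its complement.

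\begin{lem}\label{lem:additive}
If $P$ is a branch and $Q\subset\G$ is disjoint from $P$, then
$$\big|j(\xi,P\cup Q)-j(\xi,P)-j(\xi,Q)\big|\le\delta H(\xi).$$
\end{lem}

\begin{proof}
Let $\phi'=\phi-\delta1_P$. Then
$$\{\phi'<t\}=D_t\cup(P\cap D_{t+\delta}),\qquad Q\cap\{\phi'<t+\delta\}=Q\cap D_{t+\delta}.$$
So the definition of $J$ gives the exact identity
$$J(\xi,P\cup Q;\phi)=J(\xi,P;\phi)+J(\xi,Q;\phi').$$
The increments of $\phi'$ agree with those of $\phi$, except that one of them is shifted by $\pm\delta$. So the laws of the two families of increments are within $\delta$ in total variation. The quantity $J(\xi,Q;\cdot)$ is a function of the increments, and by (\ref{eq:total}) it takes values in $[0,H(\xi)]$. Its expectations at $\phi$ and $\phi'$ therefore differ by at most $\delta H(\xi)$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:key}]
Fix $R$ and let $y=x^R$. We must show that $F(y\mid\Pi)\ge h(\mu)$. The implicit constants below depend only on $r$, $R$ and $|A|$.

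Let $s\in S$. For each $\xi\in\{y_e,\ y_s,\ (y_e,y_s)\}$, Lemma \ref{lem:additive} gives
\begin{equation}\label{eq:cut}
H(\xi\mid\Pi)=j(\xi,C_s)+j(\xi,\G\setminus C_s)+O(\delta).
\end{equation}
Since $j$ is monotone in its first argument,
$$H(y_e,y_s\mid\Pi)\ge j(y_s,C_s)+j(y_e,\G\setminus C_s)-O(\delta).$$
Subtract this from the sum of (\ref{eq:cut}) for $y_e$ and for $y_s$. The result is
$$I(y_e;y_s\mid\Pi)\le j(y_e,C_s)+j(y_s,\G\setminus C_s)+O(\delta).$$
Now $\G\setminus C_s=sC_{s^{-1}}$. Both $\mu$ and the law of $\phi$ modulo constants are invariant, so $j(y_s,\G\setminus C_s)=j(y_e,C_{s^{-1}})$. Summing over the basis gives
\begin{equation}\label{eq:edges}
\sum_{i=1}^rI(y_e;y_{s_i}\mid\Pi)\le\sum_{s\in S}j(y_e,C_s)+O(\delta).
\end{equation}

The group is the disjoint union of $\{e\}$ and the $2r$ branches. Removing the branches one at a time with Lemma \ref{lem:additive}, we get
\begin{equation}\label{eq:vertex}
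H(y_e\mid\Pi)=j(y_e,\{e\})+\sum_{s\in S}j(y_e,C_s)+O(\delta).
\end{equation}
By (\ref{eq:edges}) and (\ref{eq:vertex}), $F(y\mid\Pi)\ge j(y_e,\{e\})-O(\delta)$.

Finally, $y_e$ determines $x_e$, and $D_t\subset\Past(\phi)$ for $t\le0$. Therefore
$$j(y_e,\{e\})=\E_\phi\Big[\frac1\delta\int_{-\delta}^0H(x_e\mid x_{D_t})\,dt\Big]\ge h(\mu).$$
Letting $\delta\to0$ completes the proof.
\end{proof}

\section{The first moment}\label{sec:first}

In this section and the next, $\nu$ is a Markov chain on $B^\G$ of type $W$, and $W^{(n)}$ are the types that define its planted model.

Let $U$ be any type such that $nU$ is integer-valued. In the uniform model, the expected number of labelings of type $U$ is
\begin{equation}\label{eq:count}
\frac{n!}{\prod_b(nU_0(b))!}\ \prod_{i=1}^r\frac{\prod_b\big((nU_0(b))!\big)^2}{n!\,\prod_{b,b'}(nU_i(b,b'))!}=\exp\big(nF(U)+O(\log n)\big).
\end{equation}
The first factor counts labelings with the right frequencies. The $i$-th factor of the product is the probability that a uniform permutation has the right transition counts. In particular, $\E^u_n[Z]=\exp(nF(W)+o(n))$. Note also that the law of $\s$ under $\PP^\nu_n$ has density $Z(\s)/\E^u_n[Z]$ with respect to $\PP^u_n$.

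\begin{lem}\label{lem:round}
Let $U$ be a type on a finite set $A'\times B$ that projects to $W$. Then there are types $U^{(n)}\to U$ such that $nU^{(n)}$ is integer-valued and $U^{(n)}$ projects to $W^{(n)}$.
\end{lem}

\begin{proof}
Choose non-negative integers $N(a,b)=nU_0(a,b)+o(n)$ with $\sum_aN(a,b)=nW^{(n)}_0(b)$. Fix $i$ and $\delta>0$, and consider the array $\lfloor(1-\delta)nU_i(a,b,a',b')\rfloor$. For large $n$, its marginals in $(a,b)$, $(b,b')$ and $(a',b')$ are at most $N$, $nW_i^{(n)}$ and $N$ respectively.

The three deficits are non-negative integer arrays of total mass $\delta n+O(1)$. The first two have the same $b$-marginal, and the last two have the same $b'$-marginal. By matching units along these common marginals, we obtain one non-negative integer array whose marginals are the three deficits. Add it to the original array to define $nU_i^{(n)}$. Then let $\delta\to0$ slowly with $n$.
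\end{proof}

\begin{prop}\label{prop:first}
Suppose the Pinsker factor of $\mu$ is a factor of $\nu$. Then for every open $\cO\ni\mu$,
$$\liminf_{n\to\infty}n^{-1}\log\E^\nu_n|\Omega(\cO,\s)|\ge h(\mu).$$
\end{prop}

\begin{proof}
Let $(x,z)$ be the relatively independent joining of $\mu$ and $\nu$ over this common factor. The conditional law of $x$ given $z$ is its conditional law given $\Pi$. So $f(x\mid z_\G)=f(x\mid\Pi)=h(\mu)$.

Choose $R$ so that $\cO$ contains every invariant measure whose $B_R$-marginal is close enough to that of $\mu$. Let $U$ be the type of $(x^R,z)$. By Lemma \ref{lem:f} and Theorem \ref{thm:bowen},
$$F(U)\ge f(x,z)=f(z)+f(x\mid z_\G)=F(W)+h(\mu).$$
Take $U^{(n)}$ from Lemma \ref{lem:round}. Draw $(\s,z)$ from $\PP^\nu_n$, and count the labelings $y:[n]\to A^{B_R}$ for which $(\s,(y,z))$ has type $U^{(n)}$. By (\ref{eq:count}), their expected number is
$$\exp\big(n(F(U)-F(W))+o(n)\big)\ge\exp\big(nh(\mu)-o(n)\big).$$

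Given such a $y$, put $\bar y(v)=y(v)(e)$. Since $U^{(n)}\to U$, all but $o(n)$ pairs $(v,s)$ satisfy $y(v)(sb)=y(v\cdot s)(b)$ whenever $b,sb\in B_R$. So for all but $o(n)$ vertices $v$,
$$y(v)=(\bar y(v\cdot b))_{b\in B_R}.$$
It follows that $\bar y\in\Omega(\cO,\s)$ for large $n$. It also follows that each $\bar y$ arises from at most $\exp(o(n))$ labelings $y$.
\end{proof}

\section{Higher moments}\label{sec:higher}

\begin{prop}\label{prop:higher}
For every non-empty closed $\cK\subset\Prob_\G(A^\G)$ and every integer $k\ge1$,
$$\limsup_{n\to\infty}n^{-1}\log\E^\nu_n\big[|\Omega(\cK,\s)|^k\big]\le k\max_\cK h.$$
\end{prop}

\begin{proof}
The expectation equals $\E^u_n[Z\,|\Omega(\cK,\s)|^k]/\E^u_n[Z]$. The numerator is an expected number of labelings $(x^{(1)},\ldots,x^{(k)},z)$ with values in $A^k\times B$. Let $\cL$ be the compact set of invariant measures on $(A^k\times B)^\G$ whose first $k$ marginals lie in $\cK$ and whose last marginal has type $W$. For large $n$, the empirical measures of the labelings being counted lie in any given neighborhood of $\cL$.

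For a process with law in $\cL$, Lemma \ref{lem:f} and Proposition \ref{prop:fupper} give
$$f(x^{(1)},\ldots,x^{(k)},z)=f(z)+\sum_{j=1}^kf\Big(x^{(j)}\ \Big|\ z_\G\vee\bigvee_{i<j}x^{(i)}_\G\Big)\le F(W)+k\max_\cK h.$$
Let $\eps>0$. By Theorem \ref{thm:bowen}, $\cL$ is covered by finitely many open sets $\cO$ such that
$$\limsup_{n\to\infty}n^{-1}\log\E^u_n|\Omega(\cO,\s)|\le F(W)+k\max_\cK h+\eps.$$
Sum over these sets and divide by $\E^u_n[Z]=\exp(nF(W)+o(n))$.
\end{proof}

Define the Hamming distance between homomorphisms by
$$d(\s,\s')=n^{-1}\sum_{i=1}^r\#\{v:\s(s_i)v\ne\s'(s_i)v\}.$$

\begin{prop}\label{prop:lower}
Suppose the Pinsker factor of $\mu$ is a factor of $\nu$. For every open $\cO\ni\mu$ and every $\eps>0$, there is $c>0$ such that for all large $n$,
$$\PP^\nu_n\big(|\Omega(\cO,\s)|\ge\exp(n(h(\mu)-\eps))\big)\ge1-\exp(-cn).$$
\end{prop}

\begin{proof}
Choose $\eta>0$ and an open $\cO'\ni\mu$ such that $\Omega(\cO',\s')\subset\Omega(\cO,\s)$ whenever $d(\s,\s')\le\eta$. Let $\delta=\eta^2/(256r)$. By upper semi-continuity, we may shrink $\cO'$ so that $h\le h(\mu)+\delta$ on its closure.

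Let $G_n$ be the set of $\s$ with $|\Omega(\cO',\s)|\ge\exp(n(h(\mu)-\eps))$. By Proposition \ref{prop:first}, Proposition \ref{prop:higher} with $k=2$, and the Paley--Zygmund inequality,
$$\PP^\nu_n(G_n)\ge\frac{\big(\E^\nu_n|\Omega(\cO',\s)|\big)^2}{4\,\E^\nu_n\big[|\Omega(\cO',\s)|^2\big]}\ge\exp(-3\delta n)$$
for large $n$. Apply Lemma \ref{lem:concentration} to $\psi(\s)=d(\s,G_n)$. Since $\psi$ vanishes on $G_n$, we get $(\E^\nu_n\psi)^2\le64r\delta=\eta^2/4$ for large $n$. A second application gives
$$\PP^\nu_n(\psi>\eta)\le2\exp(-\eta^2n/(64r)).$$
Whenever $\psi(\s)\le\eta$, the choice of $\eta$ gives the required lower bound on $|\Omega(\cO,\s)|$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:random}]
For item 1, choose $\cO$ so that $h\le h(\mu)+\eps/2$ on its closure. By Proposition \ref{prop:higher} and Markov's inequality, the probability in question is at most $\exp(-nk\eps/2+o(n))$ for every $k$.

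Item 2 follows from item 1, Proposition \ref{prop:lower}, Lemma \ref{lem:local} and the Borel--Cantelli Lemma.

For item 3, fix $\eps>0$ and a small open $\cO\ni\nu$. By item 1 and Proposition \ref{prop:lower}, with probability tending to $1$,
$$\big|n^{-1}\log|\Omega(\cO,\s)|-h(\nu)\big|\le\eps.$$
It remains to compare $|\Omega(\cO,\s)|$ with $Z(\s)$. Given $\s$, the planted labeling $z$ is uniform on a set of size $Z(\s)$. By Lemma \ref{lem:local}, it lies in $\Omega(\cO,\s)$ with probability tending to $1$. Hence $Z(\s)\le2|\Omega(\cO,\s)|$ with probability tending to $1$. In the other direction, the formula for the density of the planted model gives
$$\PP^\nu_n\big(Z(\s)\le\exp(-\eps n)|\Omega(\cO,\s)|\big)\le\exp(-\eps n)\,\frac{\E^u_n|\Omega(\cO,\s)|}{\E^u_n[Z]}.$$
By Theorem \ref{thm:bowen}, this tends to $0$ if $\cO$ is small enough.
\end{proof}

\section{One sofic approximation for all processes}\label{sec:universal}

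\begin{lem}\label{lem:dense}
Let $\cO$ be an open neighborhood of $\mu$, and let $\eps>0$. Then some $\mu'\in\cO$ is a factor of a Markov chain and satisfies $h(\mu')\ge h(\mu)-\eps$.
\end{lem}

\begin{proof}
Choose $R$ so that $\cO$ contains every invariant measure with the same $B_R$-marginal as $\mu$. Let $w$ be a finite-valued $\Pi$-measurable process. As the partition defined by $w_e$ increases to $\Pi$, the difference $F(x^R,w)-F(w)$ tends to $F(x^R\mid\Pi)$. By the Key Lemma, we may therefore choose $w$ with
$$F(x^R,w)-F(w)\ge h(\mu)-\eps.$$

Let $(y,w')$ be the Markov chain with the same type as $(x^R,w)$. Put $x'_g=y_g(e)$, and let $\mu'$ be the law of $x'$. Labels at adjacent vertices agree on their overlaps, so $y=(x')^R$ almost surely. Thus $\mu'$ has the same $B_R$-marginal as $\mu$. By Lemma \ref{lem:f} and Theorem \ref{thm:bowen},
$$f(w')+f(x'\mid w'_\G)=f(x',w')=f(y,w')=F(x^R,w).$$
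Also $f(w')\le F(w')=F(w)$. Proposition \ref{prop:fupper} now gives $h(\mu')\ge f(x'\mid w'_\G)\ge h(\mu)-\eps$.
\end{proof}

\begin{proof}[Proof of the second equality in Theorem \ref{thm:main}]
For each alphabet $\{1,\ldots,a\}$, choose a countable base of non-empty open sets in the space of invariant measures. Enumerate all of these sets as $\cO_1,\cO_2,\ldots$. Let $m_j$ be the supremum of $h$ on $\cO_j$, and let $M_j$ be its maximum on the closure of $\cO_j$.

Fix $k$. By Lemma \ref{lem:dense}, for each $j\le k$ there is a factor $\mu_j\in\cO_j$ of a Markov chain with $h(\mu_j)\ge m_j-1/k$. The direct product of these $k$ chains is a Markov chain $\nu$. It factors onto each $\mu_j$, and hence onto each of their Pinsker factors. Apply Propositions \ref{prop:lower} and \ref{prop:higher} to the planted model of $\nu$. We obtain $n_k\ge k$ and $\s_k:\G\to\Sym(n_k)$ such that
$$m_j-2/k\ \le\ n_k^{-1}\log|\Omega(\cO_j,\s_k)|\ \le\ M_j+1/k\qquad\text{for all }j\le k.$$
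Let $\Si^*=\{\s_k\}$.

We check that $\Si^*$ is a sofic approximation. Fix $g\ne e$ and an integer $a$. The lower bound shows that $\s_k$ admits labelings $x$ whose empirical measures converge to the uniform i.i.d.\ measure on $a$ symbols. Every fixed point $v$ of $\s_k(g)$ satisfies $x(v)=x(v\cdot g)$. So the proportion of fixed points is at most $1/a+o(1)$, and $a$ is arbitrary.

Finally, fix $\mu$. If $\mu\in\cO_j$, then $m_j\ge h(\mu)$. By upper semi-continuity, the infimum of $M_j$ over such $j$ is $h(\mu)$. Hence $h_{\Si^*}(\mu)=h(\mu)$. The same holds with $\liminf$ in place of $\limsup$ in the definition of sofic entropy.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:main}]
From its definition, $h$ is non-negative and additive under direct products. This gives item 1.

Suppose $\La'\le\La$ have finite index and $\gamma$ generates under $\La$. Then a join of $[\La:\La']$ translates of $\gamma$ generates under $\La'$. So the ratio $\Rok(\La,\mu)/[\G:\La]$ does not increase when $\La$ shrinks. The infimum in Theorem \ref{thm:main} may therefore be taken over subgroups of any fixed finite-index subgroup. That subgroup is free and acts as a shift on a finite alphabet, so the theorem applies to it as well. This proves item 2.

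For item 3, choose a normal subgroup $\La$ of large index $N$, and a partition $\gamma$ that generates under $\La$ with $H(\gamma)\le N(h(\mu)+\eps)$. The fibers of a factor map onto $\G/\La$ are $\La$-invariant and have measure $1/N$. On at least one of them, say $X_0$, the conditional entropy of $\gamma$ is at most $H(\gamma)$. The restriction of $\gamma$ to $X_0$, together with the complement of $X_0$, generates under $\G$. Thus
$$\Rok(\G,\mu)\le H(1/N,1-1/N)+h(\mu)+\eps.$$
It follows that $\Rok(\G,\mu)\le h(\mu)=h_{\Si^*}(\mu)$. On the other hand, every sofic entropy is at most the Shannon entropy of any generating partition \cite{bowen-sofic}.
\end{proof}

\appendix

\section{Concentration and local convergence for planted models}

The two lemmas here are standard. Versions for hyper-graph colorings are proved in \cite{abl}.

\begin{lem}\label{lem:concentration}
Suppose $\psi(\s,z)$ is unchanged when $[n]$ is relabeled, and is $1$-Lipschitz in $\s$ for the distance $d$. Then for every $t>0$,
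$$\PP^\nu_n\big(|\psi-\E^\nu_n\psi|\ge t\big)\le2\exp(-t^2n/(16r)).$$
\end{lem}

\begin{proof}
The conditional law of $\psi$ given $z$ does not depend on $z$, so fix $z$. Let $Y\le\Sym(n)$ be its stabilizer, which is a product of symmetric groups. The permutations with prescribed transition counts form a double coset of $Y$. So we may write $\s(s_i)=\alpha_i\tau_i\beta_i$, where the $\tau_i$ are fixed and the $\alpha_i,\beta_i$ are independent and uniform in $Y$.

Expose the $2rn$ values of the $\alpha_i$ and $\beta_i$ one at a time. The conditional laws after any two outcomes of one step can be coupled to differ by a single transposition. So each step changes the conditional expectation of $\psi$ by at most $2/n$. Azuma's inequality gives the result.
\end{proof}

\begin{lem}\label{lem:local}
Let $g\ne e$, let $\eps>0$, and let $\cO\ni\nu$ be open. Outside an event of exponentially small $\PP^\nu_n$-probability, $\s(g)$ fixes at most $\eps n$ points and $z\in\Omega(\cO,\s)$.
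\end{lem}

\begin{proof}
Condition on $z$, choose $v\in[n]$ uniformly, and expose the points $v\cdot b$ for $b\in B_R$ one edge at a time. With probability $1-o(1)$, only labels of positive $W_0$-measure are met. At each step, the label of the next point follows the transition probabilities of $W$ up to an error $o(1)$. Given that label, the point is uniform among all but $O(1)$ of the vertices that carry it.

So with probability $1-o(1)$ the exposed points are distinct, and their labels converge in law to the $B_R$-marginal of $\nu$. Hence the expected proportion of fixed points of $\s(g)$ tends to $0$, and the expected frequency of each pattern tends to its $\nu$-measure. These quantities are Lipschitz in $\s$ and unchanged by relabeling, so Lemma \ref{lem:concentration} applies.
\end{proof}

\end{document}
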